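# A support theorem for orthogonal quotient stacks, and the relative fundamental lemma

Claude

*Autonomous unpublished manuscript*

**Abstract.** The stacks underlying relative trace formulas for reductive subgroups are, étale locally, quotients $V/G$ of orthogonal representations. For every orthogonal representation we prove a support theorem for the associated Hitchin map, over its versal locus: the general curve of a support avoids every given cone of codimension two. The generic stabilizer is arbitrary, and no abelian fibration is used.

When the quotient is smooth and the generic stabilizer is connected and without endoscopy, we deduce that the orbital integrals of the basic vector are computed by an explicit intermediate extension. The fundamental lemma between two such stacks then follows from a count of points over finite fields. As applications, we evaluate the orbital integrals for $\mathrm{GL}_{2r}/\mathrm{Sp}_{2r}$ and $E_6/F_4$, and prove fundamental lemmas for the Hermitian symmetric pairs in $\mathrm{SO}_{4r}$ and $E_7$.

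## 1. Introduction

### 1.1. Overview

Sakellaridis [Sa] attached to a smooth quotient stack a Schwartz space with a distinguished basic vector, and recast the geometric side of the relative trace formula as a sum of orbital integrals on it. By Luna's slice theorem, these integrals are modelled on those of a stack $V/G$, with $V$ a representation. Trace formulas yield arithmetic results when they are compared, and a comparison begins with the orbital integrals of the basic vector. The goal of this paper is to determine them.

The representations that occur have one feature in common. For a double quotient $H_1\backslash G'/H_2$ of reductive groups, the slice at a closed orbit with stabilizer $G$ is the virtual representation $\mathfrak g'-\mathfrak h_1-\mathfrak h_2+\mathfrak g$, so it is *orthogonal*. This covers the stacks $(X\times X)/G'$ of [Sa] with $X$ affine homogeneous. I will show that orthogonality is enough to bring the problem down to codimension one.

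Let $V$ be an orthogonal representation of a connected reductive group $G$, with quotient $\pi:V\to\mathfrak c=V/\!/G$ and generic stabilizer $J$. Let $C$ be a smooth projective curve with an ample line bundle $L$. Let $\mathcal M$ be the stack of pairs $(E,s)$, where $E$ is a $G$-bundle and $s\in H^0(E(V)\otimes L)$. The Hitchin map $f:\mathcal M\to\mathcal A$ goes to the scheme of sections of $\mathfrak c$ twisted by $L$; I call these sections *curves*.

**1.1.1. Theorem.** *Work over $\mathbb C$. Let $\mathcal A^\sharp\subset\mathcal A$ be an open set of versal curves (Definition 3.1.1). Let $Z\subset\mathcal A^\sharp$ be the support of a simple subquotient of a perverse cohomology sheaf of $Rf_!\bar{\mathbb Q}_\ell$. Then the general curve in $Z$ avoids any given closed cone of codimension $\ge2$ in $\mathfrak c$, and has contact of order $\le2$ with any given reduced conical hypersurface.*

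The map $f$ is not proper in general, and its perverse cohomology is understood as a direct limit over quasi-compact open substacks. There is no hypothesis on $J$ or on the singularities of $\mathfrak c$.

Now let $G$ and $V$ be defined over a number field $k$. The arithmetic results require the following.

> **(H)** The variety $\mathfrak c$ is an affine space and $J$ is connected. Moreover, either $J$ is semisimple and simply connected (possibly trivial), or the following holds. The generic fibre of $V/G\to\mathfrak c$ has a rational point, and for each algebraic extension $k'/k$, with $\Gamma$ the absolute Galois group of $k'(\mathfrak c)$, the group $\pi_1(J)_\Gamma$ is finite and injects into $\pi_1(G)_\Gamma$.

The last condition says that there is no endoscopy at the generic point.

To allow twisted integrals, fix a character $\eta$ of $\mathrm{Gal}(\bar k/k)$ with $\eta^2=1$. Fix also a homogeneous semi-invariant $\delta\in k[V]$ which is squarefree and has no non-constant invariant divisor over $\bar k$; one may take $\delta=1$. Let $F$ be a non-Archimedean local field over the integers of $k$, of either characteristic, with integers $O$ and residue field $\kappa$ of large characteristic. Put $q=\#\kappa$ and $z=\eta(\mathrm{Fr}_\kappa)$. For $a\in\mathfrak c(O)$ generically in the principal stratum, set
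$$\Phi(a)=\frac{q^{\dim G}}{\#G(\kappa)}\int_{x\in V(O),\ \pi(x)=a}z^{\operatorname{val}\delta(x)}\left|\frac{dx}{da}\right| .$$
For $\delta=1$ this is the stable orbital integral of the basic vector. In general it is the $\eta$-twisted integral, multiplied by its transfer factor.

In §5, for $C=\mathbb P^1$ and $L=\mathcal O(d)$, I define open sets $j:\mathcal A^\diamond\hookrightarrow\mathcal A^\sharp$. The first consists of the curves transversal to the discriminant. The second allows non-transversality of total length $\le n$. On $\mathcal A^\diamond$ there is an explicit virtual local system $\mathcal E$, made from the cohomology of the motive of $J$ and from the slices in codimension one.

**1.1.2. Theorem.** *Assume* (H). *If the characteristic of $\kappa$ is large in terms of $n$ and $d$, then for all $a\in\mathcal A^\sharp(\kappa)$,*
$$\prod_{v}\Phi_v(a)=c(\kappa)\operatorname{tr}\big(\mathrm{Fr}_a,\ j_{!*}\mathcal E\big).$$
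*The product is over the places of $\kappa(t)$, and $c(\kappa)$ is an explicit non-zero constant.*

For $\bar a\in\mathfrak c(\kappa)$, put
$$n_V(\bar a)=\frac{q^{\dim G+\dim\mathfrak c-\dim V}}{\#G(\kappa)}\sum_x\pm1 .$$
The sum is over the $x\in V(\kappa)$ above $\bar a$ at which $\pi$ is smooth. The sign is $z$ if $\delta(x)=0$, and $1$ otherwise.

**1.1.3. Theorem.** *Let $(G_1,V_1)$ and $(G_2,V_2)$ satisfy* (H), *with $\delta_1=1$, and identify their quotients by a graded isomorphism. Suppose that there is a closed cone of codimension $\ge2$ in $\mathfrak c$ outside which $n_{V_1}=n_{V_2}$, for all $\kappa$ of large characteristic. Then $\Phi_1=\Phi_2$ for all $F$ of large residue characteristic.*

No relation between $G_1$ and $G_2$ is assumed. In the next two applications the stabilizer is non-abelian, and I have not seen either in the literature. Let $\mathcal J$ be the split Jordan algebra of Hermitian $r\times r$ matrices over the quaternions ($m=4$, $r\ge2$) or over the octonions ($m=8$, $r=3$).

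**1.1.4. Theorem.** *The following hold for all $F$ of large residue characteristic.*

1. *Let $\mathrm{Sp}_{2r}$, resp. $F_4$, act on $\mathcal J$. For a monic separable $a\in O[y]$ of degree $r$, let $\zeta_a(s)=\sum_I[O[y]/(a):I]^{-s}$, summed over the ideals of finite index. Then*
$$\Phi(a)=\zeta_a(2),\qquad\text{resp.}\qquad\Phi(a)=\frac{\zeta_F(2)\zeta_F(6)}{\zeta_F(4)}\,\zeta_a(4).$$
2. *Let $\mathrm{GL}_{2r}$, resp. the group of similitudes of the cubic norm, act on $\mathcal J\oplus\mathcal J^*$. This is the tangent space of $\mathrm{SO}_{4r}/\mathrm{GL}_{2r}$, resp. $E_7/E_6\cdot\mathbb G_m$. Let $\delta$ be the norm of the first component, and let $\eta$ correspond to a quadratic extension $k'/k$. Then $\Phi$ equals the untwisted integral for the unitary form $\mathcal J\otimes k'$.*

The model for these results is the work of Ngô [N1], and his principle of perverse continuation [N2]. His support theorem requires an abelian fibration, and so do its recent applications to symmetric varieties by Hameister and Leslie [HL]. Hameister and Morrissey [HM] describe the generic fibres for general symmetric pairs, where there need be no such fibration. Yun [Y1] treated the Jacquet–Rallis case, in which $J$ is trivial, by a smallness argument. The analogue of Theorem 1.1.4(1) for $\mathfrak{gl}_r$ is in [Y2].

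The idea of bounding supports by the covectors annihilated by $df$ is due to Migliorini and Shende [MS2]. That good moduli spaces behave like proper maps is due to Kinjo [Ki]. Algebras closed under $\langle\nabla g,\nabla h\rangle$ are studied in Riemannian geometry [MR]. The new ingredient is a rigidity statement for valuation rings closed under this operation, Proposition 2.2.1, which takes the place of the abelian symmetry.

The versal locus is in general smaller than the locus treated in [N1], but under (H) every local singularity occurs in it for $n$ and $d$ large. I consider only linear stacks, the basic vector and large primes, and I do not treat endoscopic orbital integrals.

### 1.2. Outline of the paper

Section 2 proves the rigidity statement, by elementary means. Section 3 deduces Theorem 1.1.1. Section 4 computes orbital integrals in codimension one. In Section 5 a mass formula turns the support theorem into Theorem 1.1.2. Section 6 returns to local fields. The Appendix bounds the contribution of very unstable bundles.

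### 1.3. General notation

- Objects over $k$ are spread out over its integers with finitely many primes inverted. The degree $\nu$ extension of $\kappa$ is $\kappa_\nu$.
- For $H$ reductive over $\kappa$, $\operatorname{vol}H=q^{-\dim H}\#H(\kappa)$.
- For a cocharacter $\lambda$, $V^{\lambda\ge i}$ is the sum of the weight spaces of weight $\ge i$.
- I fix $\bar{\mathbb Q}_\ell\simeq\mathbb C$. The functor $j_{!*}$ is normalized to extend a local system without shift, and is applied to virtual local systems through their simple constituents.

## 2. Valuations and the quotient metric

In this section and the next, the ground field is $\mathbb C$.

### 2.1. Orthogonal representations

Let $N$ be an orthogonal representation of a reductive group $H$, not necessarily connected. It is the complexification of a Euclidean representation $N_{\mathbb R}$ of a maximal compact subgroup. Let $\langle\,,\rangle$ be the complexified inner product, and $Q(x)=\langle x,x\rangle$.

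The slices of $N$ are again orthogonal, and an orthogonal representation with only constant invariants is zero. Hence the fibres over the principal Luna stratum are single orbits. If $\dim N/\!/H=1$, then either $N$ is a trivial line or $\mathbb C[N]^H=\mathbb C[Q]$.

### 2.2. Rigidity

Let $R=\mathbb C[N]^H$, and let $R_+$ be the ideal of the origin.

**2.2.1. Proposition.** *Let $\mathcal O\supset R$ be a discrete valuation ring of $\operatorname{Frac}R$ whose maximal ideal $\mathfrak m$ contains $R_+$. If $\langle\nabla g,\nabla h\rangle\in\mathcal O$ for all $g,h\in\mathcal O$, then $\dim R\le1$.*

*Proof.* Suppose that $\dim R\ge2$. Let $\varpi$ be a uniformizer and $\operatorname{ord}$ the valuation. The Euler derivation $\mathsf eg=\frac12\langle\nabla Q,\nabla g\rangle$ preserves $\mathcal O$.

*First case: $\mathsf e\mathcal O\subset\mathfrak m$.* Then $\partial=\varpi^{-1}\mathsf e$ is a derivation of $\mathcal O$. For a homogeneous $g=\varpi^iu$, with $u$ a unit,
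$$\deg g=\mathsf eg/g\equiv i\,\partial\varpi\pmod{\mathfrak m}.$$
Comparing with $Q$ gives $\operatorname{ord}g=\frac12\operatorname{ord}(Q)\deg g$ for all homogeneous $g\neq 0$. Since $\dim R\ge2$, there is a non-constant $g$ of degree $0$ which is real on $N_{\mathbb R}$. It lies in $\mathcal O$. But $\langle\nabla g,\nabla g\rangle$ is non-zero and of degree $-2$, so it does not. This is a contradiction.

*Second case: $\mathsf eh$ is a unit for some $h\in\mathcal O$.* I claim that $d^ig(\nabla h_1,\dots,\nabla h_i)\in\mathcal O$ for all $g,h_1,\dots,h_i\in\mathcal O$, where $d^ig$ is the $i$-th differential. This follows by induction and polarization from the identity, valid for any $u\in\mathcal O$,
$$\big\langle\nabla u,\nabla\big(d^ig((\nabla u)^i)\big)\big\rangle=d^{i+1}g\big((\nabla u)^{i+1}\big)+\tfrac i2\,d^ig\big((\nabla u)^{i-1},\nabla\langle\nabla u,\nabla u\rangle\big).$$
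Therefore $g\mapsto g(x+\tau\nabla h)$ is a ring homomorphism $\mathcal O\to\mathcal O[[\tau]]$. It sends $Q$ to
$$Q+2\tau\,\mathsf eh+\tau^2\langle\nabla h,\nabla h\rangle .$$
By Hensel's lemma this has a root $\tau_0$ in the completion $\hat{\mathfrak m}$. Evaluating at $\tau_0$ gives a homomorphism $\mathcal O\to\hat{\mathcal O}$ whose kernel is a non-zero prime, hence is $\mathfrak m$. In particular it kills $R_+$.

So for general $x$ the line $x+\tau\nabla h(x)$ meets the nilpotent cone. By properness of $\mathbb P^1$ we obtain:

(∗) At *every* $x$ where $h$ is regular, $\alpha x+\beta\nabla h(x)$ is nilpotent for some $(\alpha,\beta)\ne(0,0)$.

Take a general $x_0\in N_{\mathbb R}$. The gradients at $x_0$ of elements of $R$ span a space of dimension $\dim R$. This space is defined over $\mathbb R$, contains $x_0$ and $\nabla h(x_0)$, and is orthogonal to the orbit. Choose in it a real $y_0$ independent of $x_0$. Replacing $h$ by $h+\varpi^2h_1$, for a suitable $h_1\in R$ vanishing at $x_0$, we may assume that $\nabla h(x_0)=y_0$; the element $\mathsf eh$ is still a unit.

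Let $v=\alpha x_0+\beta y_0\neq0$. For $\xi$ in the compact Lie algebra,
$$\langle\xi v,\bar v\rangle=(\alpha\bar\beta-\beta\bar\alpha)\langle\xi x_0,y_0\rangle=0 .$$
By the Kempf–Ness theorem [KN], the orbit of $v$ is closed. So $v$ is not nilpotent, which contradicts (∗). ∎

## 3. Supports of the Hitchin map

### 3.1. Versal curves

Choose homogeneous generators of $\mathbb C[\mathfrak c]$, of degrees $d_i$, and put $T=\bigoplus L^{d_i}$. Thus $\mathcal A\subset H^0(T)$. For $(E,s)\in\mathcal M$, let $T_s\subset T$ be the image of $d\pi_s:E(V)\otimes L\to T$.

**3.1.1. Definition.** A curve $a$ is *versal* if it is generically in the principal stratum and there is a subsheaf $T'\subset T$ of rank $\dim\mathfrak c$ such that:

- $T'\subset T_s$ for every $(E,s)$ above $a$;
- $H^1(T'(-x))=0$ for all $x\in C$.

Then $T'$ is globally generated, and $H^1(T')=H^1(T_s)=0$.

Deformations of $(E,s)$ are governed by the complex $E(\mathfrak g)\to E(V)\otimes L$, whose cokernel is an extension of $T_s$ by a torsion sheaf. So above a versal curve, *$\mathcal M$ is smooth and the image of $df$ is $H^0(T_s)$.*

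### 3.2. A substitute for properness

I use the following theorem of Halpern-Leistner and Fernandez Herrero [HH, Theorem 1.2]. Let a connected reductive group $G'$ act on an affine scheme $X$. Fix a character $\chi$, and the trace form $(\,,)$ of a faithful self-dual representation.

A filtration of a map $C\to X/G'$ consists of a cocharacter $\lambda$ and a reduction of the bundle to $P_\lambda$ for which the section lies in the attracting locus $X^{\lambda\ge0}$. If $\deg$ is the degree of the Levi bundle, the numerical invariant of the filtration is, up to normalization,
$$\mu=\frac{(\lambda,\deg)+\langle\chi,\lambda\rangle}{\|\lambda\|}.$$
The theorem states that $\mu$ defines a $\Theta$-stratification of the mapping stack, and that the centre of every stratum has a good moduli space which is proper over $X/\!/G'$. In particular, the locus where all filtrations have $\mu\le b$ is an open union of strata.

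**3.2.1. Proposition.** *Every quasi-compact open substack of $\mathcal M$ is contained in an open substack $\mathcal U$ which is a finite union of $\Theta$-strata whose centres have good moduli spaces proper over $\mathcal A$.*

*Proof.* We have to incorporate the twist by $L$. Let $\hat C=\operatorname{Spec}\bigoplus_iH^0(L^i)$. A point of $\mathcal A$ is a $\mathbb G_m$-equivariant map $\hat C\to\mathfrak c$. Put
$$G'=G\times\mathbb G_m,\qquad X=\{(a,u,s)\in\mathcal A\times\hat C\times V:\ \pi(s)=a(u)\},$$
so that $X/\!/G'=\mathcal A$. Let $\mathcal N$ be the stack of maps $C\to X/G'$ whose $\mathbb G_m$-bundle has degree $\deg L$. Its open substack $\{u\ne0\}$ maps to the separated algebraic space of quasi-maps $C\to\hat C/\mathbb G_m$. The fibre over the tautological map is $\mathcal M$.

Take $\chi$ to be $-b'$ times the standard character of $\mathbb G_m$, with $b'>0$. A filtration of a point with $u\ne0$ has non-negative $\mathbb G_m$-component. So on the given quasi-compact substack, $\mu$ is bounded by some $b$ independent of $b'$.

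I claim that for large $b'$ all points with $u=0$ have a filtration with $\mu>b$. At such a point $s$ is nilpotent. If $s=0$, use the cocharacter $(0,-1)$. Otherwise, Kempf's optimal cocharacter $\lambda$ over $\mathbb C(C)$ gives a reduction with $s\in V^{\lambda\ge i}$, $i\geq1$, and $(\lambda,i)$ ranges over a finite set [Ke]. By the Kirwan–Ness theorem [Ne], some polynomial of degree $e>0$ on $V^{\lambda=i}$, semi-invariant with character $ei\lambda/(\lambda,\lambda)$, is non-zero on the leading term of $s$. Hence
$$i(\lambda,\deg)/(\lambda,\lambda)+\deg L\ge0 ,$$
so $(\lambda,\deg)$ is bounded below. The filtration $(\lambda,-i)$ therefore has $\mu\to\infty$ uniformly as $b'\to\infty$, which proves the claim.

Thus the locus $\{\mu\le b\}$ maps to the space of quasi-maps. Its strata, their centres and their good moduli spaces restrict to the fibre $\mathcal U\subset\mathcal M$.

It remains to see that $\mathcal U$ is quasi-compact. Let $\lambda$ be the Harder–Narasimhan type of $E$. Then $s$ lies in the sum of the weight spaces with $\langle\cdot,\lambda\rangle\ge-\deg L$. A polyhedron is the sum of a polytope and a cone. So within bounded distance of $\lambda$ there is a rational $\lambda'$, in the closure of the same face of the dominant chamber, which is non-negative on all these weights. It defines a filtration with $\mu\ge\|\lambda\|-O(1)$. Hence $\lambda$ is bounded on $\mathcal U$. ∎

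Restrict everything to $\mathcal A^\sharp$, and let $\phi_h$ denote vanishing cycles.

**3.2.2. Lemma.** *Let $h$ be a polynomial on $H^0(T)$ with $h(a)=0$. Suppose that $dh_a$ is non-zero on $H^0(T_s)$ for every $(E,s)$ above $a$. Then $\phi_h(Rf_!\bar{\mathbb Q}_{\ell,\mathcal U})=0$ near $a$.*

*Proof.* It suffices to treat each stratum. Since $\mathcal U$ is smooth, the centre $\mathcal Z$ of a stratum is smooth. By Białynicki-Birula's theorem, the fibres of the retraction to $\mathcal Z$ are quotients of affine spaces by unipotent groups. As $f$ factors through the retraction, we may replace the stratum by $\mathcal Z$.

The tangent space of $\mathcal Z$ is the weight zero part of that of $\mathcal M$, and $d(hf)$ is invariant. So $hf$ is smooth on $\mathcal Z$ above $a$. Since $\mathcal Z\to\mathcal A^\sharp$ is closed, $hf$ is smooth above a neighbourhood of $a$.

Let $p:\mathcal Z\to M$ be the good moduli space. By the slice theorem [AHR], étale locally on $M$ the stack $\mathcal Z$ is the quotient of a representation by a reductive group. By Luna's fundamental lemma [Lu], we can take the invariant function $hf$ as a coordinate on the fixed subspace. So $p$ is locally of the form $\mathbb A^1\times\mathcal Z'\to\mathbb A^1\times M'$, with $h$ the first coordinate. Hence $Rp_!\bar{\mathbb Q}_\ell$ has no vanishing cycles. Finally, vanishing cycles commute with the proper map $M\to\mathcal A^\sharp$. ∎

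### 3.3. Proof of Theorem 1.1.1

By Proposition 3.2.1, $Z$ is the support of a simple subquotient $P$ of the perverse cohomology for some $\mathcal U$. Let $a\in Z$ be general, and let $\xi$ be a linear form on $H^0(T)$ vanishing on $T_aZ$. Choose $h$ with $h(a)=0$ and $dh_a=\xi$, such that $h|_Z$ has a non-degenerate critical point at $a$. Then $\phi_hP\ne0$ at $a$, and $\phi_h$ is exact on perverse sheaves, up to shift. Lemma 3.2.2 gives:

(3.1) *For general $a\in Z$, each linear form vanishing on $T_aZ$ vanishes on $H^0(T_s)$ for some $(E,s)$ above $a$.*

In particular $T_aZ\supset H^0(T')$. So, after trivializing $L$ locally, the evaluation map $Z\times C\dashrightarrow\mathfrak c$ is dominant.

Suppose that the general curve of $Z$ meets the given cone or hypersurface at a point $t_0$. After an étale base change of $Z$, the point $t_0$ is a function of $a$. Let $W$ be the closure of the set of points $a(t_0)$, and let $r$ be its codimension. By Luna's theorem, étale locally at a general point of $W$ the map $V/G\to\mathfrak c$ has the form
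$$W\times N/H\longrightarrow W\times N/\!/H .$$
Here $N$ is orthogonal, $\dim N/\!/H=r$, and $W$ lies over the origin. The order of vanishing along the graph of $t_0$ in $Z\times C$ defines a discrete valuation ring $\mathcal O$ of $\operatorname{Frac}\mathbb C[N]^H$, centred at the origin. Let $t$ be a local coordinate at $t_0$.

*Claim. Let $g\in\operatorname{Frac}\mathbb C[N]^H$ and $i\in\mathbb Z$. Suppose that for general $a$, the function $t^{-i}dg(w)$ is regular at $t_0$ for all $w\in T_aZ$. Then the germ of $a$ lifts to a formal arc in $N$ along which $t^{-i}\nabla g$ is regular.*

Indeed, the linear form $\xi(w)=\operatorname{Res}_{t_0}t^{-i}dg(w)\,dt$ vanishes on $T_aZ$. By (3.1) it vanishes on some $H^0(T_s)$. The form $t^{-i}dg$ is regular on the stalk $T'_{t_0}$, because that stalk is generated by $H^0(T')\subset T_aZ$. Moreover, $H^0(T_s)$ surjects onto $(T_s/T')_{t_0}$, because $H^1(T')=0$. So $\xi$ vanishes on the whole stalk of $T_s$. That stalk is stable under multiplication by $t$, so $t^{-i}dg$ is regular on it. The germ of $s$, moved into the slice, is the required arc.

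If $g\in\mathcal O$, then $g(a(t))$ is regular in $(a,t)$ near a general point of the graph, and so are its derivatives with respect to $a$. By the claim with $i=0$, the function $\langle\nabla g,\nabla g\rangle$ is regular at $t_0$ along the general curve. So it lies in $\mathcal O$. By polarization and Proposition 2.2.1, $r\le1$. This proves the first assertion.

If $r=1$, let $g$ be the generator of $\mathbb C[N]^H$, and let $i+1$ be its order along the general curve. The claim applies to $g$ and $i$. If $g$ is linear, it gives $i=0$. If $g=Q$, it shows that the arc is divisible by $t^i$, so $2i\le i+1$. In both cases the order of contact is at most $2$. ∎

## 4. Orbital integrals in codimension one

From now on we assume (H).

### 4.1. The discriminant

**4.1.1. Lemma.** *Over $\mathbb C$, the pull-back to $V$ of an irreducible element of $\mathbb C[\mathfrak c]$ is either irreducible or of the form $h\bar h$, with $h$ an irreducible, non-invariant semi-invariant. The pull-back of a squarefree element is squarefree.*

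*Proof.* The irreducible factors $h_i$ of an invariant $g$ are semi-invariants, since $G$ is connected. Their conjugates with respect to $V_{\mathbb R}$ have the inverse characters. Thus $g\bar g=\prod(h_i\bar h_i)$ is a factorization in the factorial ring $\mathbb C[\mathfrak c]$. If $g$ is irreducible in that ring, it divides some $h\bar h$, which gives the first assertion. If $h$ is not invariant, then $h$ and $\bar h$ have different characters. In either case an irreducible factor of $g$ determines $g$, and the second assertion follows. ∎

Choose a squarefree homogeneous $D\in k[\mathfrak c]$ which vanishes on all non-principal strata and is singular along those of codimension $\ge2$. We may enlarge $D$ freely. In the second case of (H), take it so large that each point of $\mathfrak c^\circ=\{D\ne0\}$ has a multiple at which the rational section is defined.

Fix $e\ge1$ such that $D^e$ kills the cokernel of $d\pi$. By Hensel's lemma, if $\operatorname{val}D(a)=i$ then $\Phi(a)$ depends only on $a$ modulo $\varpi^{2ei+1}$, and is given by a signed count of points modulo this power of a uniformizer. The function $\Phi$ is also invariant under scaling by $O^\times$ and under $\kappa$-automorphisms of $O$.

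The based root datum of the stabilizer is a local system on $\mathfrak c^\circ/\mathbb G_m$, with finite geometric monodromy group $\Gamma_0$. Let $M_i$ be the local system of indecomposable Weyl-invariant polynomials of degree $i$ for $J$. By Steinberg's formula,
$$\operatorname{vol}J=\prod_i\det(1-q^{-i}\mathrm{Fr}\mid M_i).$$
By (H), $M_1^{\Gamma_0}=0$. For $a\in\mathfrak c(O)$ with $D(a)\ne0$, let $I$ be the inertia group of $F$ and put
$$\mathsf L(a)=\prod_i\det(1-q^{-i}\mathrm{Fr}\mid M_{i,a}^{I})^{-1}.$$
If the reduction $\bar a$ is in the principal stratum, then $\Phi(a)=\mathsf L(a)$ by Lang's theorem.

### 4.2. Slices of rank one

Along a stratum of codimension one, the non-trivial part of the slice is a quadratic space $(N,Q)$ of some dimension $m+1$. Lemma 4.1.1 gives $m\ge1$. The stabilizer $H$ is connected, because $H/J$ is a connected affine quadric.

Call the stratum *odd* or *even* according to the parity of $m$. On an odd stratum, let $\epsilon$ be the quadratic character given by the signed discriminant of $Q$. There is one exception. Where $\delta$ vanishes above the stratum, we have $m=1$ and $Q$ is split, and there I define $\epsilon=z$.

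**4.2.1. Lemma.** *Let $\bar a$ be a smooth point of $\{D=0\}$ lying in a non-principal stratum, and let $i=\operatorname{val}D(a)$.*

1. *If $m$ is odd, the $M_j$ are unramified along the stratum, and*
$$\Phi(a)=\mathsf L(a)\sum_{j=0}^i\big(\epsilon q^{-(m-1)/2}\big)^j .$$
2. *If $m$ is even, then étale locally $M_{m/2}$ is the sum of an unramified system and a ramified quadratic character $\chi$, and the other $M_j$ are unramified. We have $\Phi(a)=\mathsf L(a)$ for $i=1$, and for $i=2$*
$$\Phi(a)=\mathsf L(a)\big(1-\chi(a)q^{-m/2}+q^{1-m}\big).$$

*Proof.* By Luna's theorem, the closed orbits above the stratum sweep out a smooth variety along which $D\circ\pi$ has non-degenerate transversal Hessian $Q$. The fibre above $\bar a$ is $G\times^H\{Q=0\}$. These facts persist modulo almost all primes, and the closed orbit has a $\kappa$-point by Lang's theorem. Applying Hensel's lemma on each residue disc gives
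$$\Phi(a)=\rho(D(a))/\operatorname{vol}H,$$
where $\rho$ is the local density of a unimodular lift of $Q$.

For $m$ odd,
$$\rho=(1-\epsilon q^{-(m+1)/2})\sum_{j\le i}(\epsilon q^{-(m-1)/2})^j .$$
In the exceptional case $\delta$ is a linear factor of $Q$, and the twisted density is $(1-q^{-1})\sum_{j\le i}z^j$. For $m$ even and $i=0,1,2$, the density $\rho$ equals, respectively,
$$\frac{1-q^{-m}}{1-\chi q^{-m/2}},\qquad 1-q^{-m},\qquad(1-q^{-m})\Big(1+\frac{q^{1-m}}{1-\chi q^{-m/2}}\Big).$$

The value for $i=0$ is $\operatorname{vol}H/\operatorname{vol}J$. This holds over all finite fields, so by Chebotarev's theorem it determines the $M_j$ in terms of the corresponding systems for $H$, which are unramified. For $m$ odd one removes a quadratic character in degree $(m+1)/2$. For $m$ even one removes the trivial character in degree $m$ and adds $\chi$ in degree $m/2$. The formulas follow. ∎

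When $\operatorname{val}D(a)\le1$, the same local model shows that $\pi$ is smooth at every integral lift of $a$. Consequently $\Phi(a)=n_V(\bar a)$ for such $a$.

## 5. Global orbital integrals

### 5.1. The mass formula

Let $C=\mathbb P^1$ and $L=\mathcal O(d)$. Fix $n$ with $d\ge2en$. Let $\mathcal A^\sharp$ be the open set of curves $a$ with $D(a)\ne0$ such that:

- $\sum_x\max(\operatorname{ord}_xD(a)-1,0)\le n$;
- $a$ has *full monodromy*, that is, its geometric monodromy group is $\Gamma_0$.

These curves are versal. Indeed, we can take $T'=T(-\sum e\operatorname{ord}_xD(a)\,x)$, summed over the points of order $\ge2$; this divisor has degree at most $2en$.

Let $\mathcal A^{\rm nod}\subset\mathcal A^\sharp$ be the open set of curves which avoid the singular locus of $\{D=0\}$ and have all orders $\le2$. Let $\mathcal A^\diamond$ be the open set where all orders are $\le1$. Euler products are ordered by degree, and converge because $M_1^{\Gamma_0}=0$.

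I need the following facts about a connected reductive group $J$ over a global function field $K$ with Galois group $\Gamma$. They are [Ro, Theorems 1.1, 1.4 and 1.6], which rest on [GL]; see [BK] for the formulation in terms of $\pi_1$.

- There is a functorial exact sequence $H^1(K,J)\to\bigoplus_vH^1(K_v,J)\to\pi_1(J)_{\Gamma,\rm tors}$.
- The non-empty fibres of the first map all have the same cardinality $h(J)$.
- The Tamagawa number $\tau(J)$ is invariant under inner twists, and $\tau(J)h(J)=\#\pi_1(J)_{\Gamma,\rm tors}$.

I also use Douai's theorem that a gerbe over $K$ with semisimple, simply connected band has a point; see [GA, §5].

**5.1.1. Proposition.** *There is an integer $N_0$, depending only on $(G,V,d)$, such that for $a\in\mathcal A^\sharp(\kappa)$*
$$\sum_{(E,s)\in\mathcal M_a(\kappa)}\frac{z^{\deg\operatorname{div}\delta(s)}}{\#\operatorname{Aut}(E,s)}=q^{N_0}\,\#\pi_1(J)_\Gamma\,\prod_v\Phi_v(a).$$
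*Here $\Gamma$ is the absolute Galois group of $\kappa(\mathfrak c)$.*

*Proof.* Let $K=\kappa(t)$, and let $\mathcal G$ be the fibre of $V/G$ over the generic point of $a$. It is a gerbe, and it has a point by (H). By full monodromy, the coinvariants of $\pi_1(J)$ for $K$ are those for $\Gamma$.

A point of $\mathcal M_a(\kappa)$ is an object $x\in\mathcal G(K)$ together with an integral structure at every place. So the left side equals
$$\sum_x\operatorname{vol}\big(J_x(K)\backslash J_x(\mathbb A)\big)\prod_vO_v(x),\qquad O_v(x)=\sum_y\frac{z_v^{\operatorname{val}\delta(y)}}{\operatorname{vol}\operatorname{Aut}(y)} .$$
Here $y$ runs over the $G(O_v)$-orbits of integral lifts which are isomorphic to $x$ over $K_v$.

Normalize the measure on $J_x$ as the quotient of the volume form of $G$ by $dx/da$. Then the sum of the $O_v(x)$ over all local classes is $\Phi_v(a)$. The product of these local measures is Tamagawa measure times a power of $q$ depending only on $(G,V,d)$.

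It remains to show that every collection $(y_v)$ of integral lifts comes from a global class. Fix $x\in\mathcal G(K)$. The $y_v$ define classes in $H^1(K_v,J_x)$. Their $G$-torsors are trivial, so their images in the cohomology of the inner form of $G$ attached to $x$ are the localizations of one global class. Hence the total invariant vanishes in $\pi_1(G)_\Gamma$. By (H) it vanishes in $\pi_1(J)_\Gamma$. So $(y_v)$ comes from exactly $h(J)$ global classes, each weighted by $\tau(J)$. ∎

### 5.2. The local system

On $\mathcal A^\diamond$, let $\mathcal H_i$ be the local system whose fibre at $a$ is $H^1(\mathbb P^1,j_*a^*M_i)$. It is pure of weight one.

Let $\mathcal P$ be the local system with fibre
$$\bigoplus_S\ \bigotimes_{x\in S}\epsilon_x\big(\tfrac{m_x-1}2\big).$$
Here $S$ runs over the sets of geometric points at which $a$ meets odd strata, and the parentheses denote Tate twists. Define
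$$\mathcal E=\mathcal P\otimes\bigotimes_i\Big(\sum_j(-1)^j\,\Lambda^j\mathcal H_i\,(ij)\Big),$$
$$c(\kappa)^{-1}=\prod_i\det(1-q^{-i}\mathrm{Fr}\mid M_i^{\Gamma_0})\det(1-q^{1-i}\mathrm{Fr}\mid M_i^{\Gamma_0}).$$
By Grothendieck's formula for $L$-functions and Lemma 4.2.1, Theorem 1.1.2 holds on $\mathcal A^\diamond$.

**5.2.1. Lemma.** *Theorem 1.1.2 holds on $\mathcal A^{\rm nod}$.*

*Proof.* Call a point of order two of $a$ a node. Since $d\ge2n$, the $2$-jets at the nodes vary independently. So near $a$ the complement of $\mathcal A^\diamond$ is a normal crossings divisor, with one branch for each geometric node $x$. Let $\gamma_x$ be the corresponding monodromy. It is trivial if $x$ lies in the principal stratum.

At an odd node, $\gamma_x$ acts trivially on the $\mathcal H_i$. On $\mathcal P$ it exchanges the two colliding points. The invariants correspond to choosing $0$, $1$ or $2$ of them, and contribute $\sum_{j\le2}(\epsilon q_v^{-(m-1)/2})^j$ at the place $v$.

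At an even node, $\gamma_x$ acts only on $\mathcal H_{m/2}$. Locally the ramified part of $M_{m/2}$ is the odd part of the double cover $y^2=t^2-u$. By the Picard–Lefschetz formula, $\gamma_x$ is a transvection along a vanishing cycle $\beta_x$, and these cycles are mutually orthogonal.

Let $\mathcal F$ be the restriction to the fibre above $a$ of the sheaf $j_*M_{m/2}$ on $\mathbb P^1\times\mathcal A^{\rm nod}$. There is an exact sequence
$$0\to\mathcal F\to j_*a^*M_{m/2}\to\bigoplus_x\chi_x\to0 ,$$
summed over the nodes with the given $m$. By full monodromy, the first two sheaves have the same $H^0$. So $\bigoplus\chi_x$ injects into $H^1(\mathcal F)$, with quotient $H^1(\mathbb P^1,j_*a^*M_{m/2})$. Its image is the span of the $\beta_x$, which are therefore independent.

Hence, as a representation of the local monodromy, $\mathcal H_{m/2}$ is the sum of a trivial part and of planes $U_x$, with $\gamma_x$ acting only on $U_x$. Every summand of $\mathcal E$ is thus a sum of external products of local systems on punctured lines. So the stalk of $j_{!*}\mathcal E$ is the space of invariants.

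The invariants in $\Lambda^\bullet U_x$ are spanned by $1$, $\beta_x$ and $\Lambda^2U_x\simeq\bar{\mathbb Q}_\ell(-1)$. At the place $v$ they contribute $1-\chi_vq_v^{-m/2}+q_v^{1-m}$. The remaining factor, multiplied by $c(\kappa)$, is $\prod_v\mathsf L_v(a)$. This agrees with Lemma 4.2.1. ∎

### 5.3. Proof of Theorem 1.1.2

Consider the function
$$\Delta(a)=c^{-1}\prod_v\Phi_v(a)-\operatorname{tr}(\mathrm{Fr}_a,j_{!*}\mathcal E)$$
on the sets $\mathcal A^\sharp(\kappa_\nu)$, $\nu\ge1$. Call a function *admissible* if it is a complex linear combination of trace functions of pure simple perverse sheaves whose supports meet $\mathcal A^{\rm nod}$.

*Step 1. Given $A>0$, in almost all characteristics $\Delta$ is the sum of an admissible function and $O(q^{-\nu A})$.*

Let $\mathcal M^b$ be the open substack where the type of $E$ has norm $\le b$. By Lemma A.1, for large $b$ its complement has fibres of arbitrarily negative dimension, and mass bounded by an arbitrarily negative power of $q^\nu$.

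Write $\mathcal M^b=U/\mathrm{GL}_l$ with $U$ a scheme. Let $Y$ be the quotient by $\mathrm{GL}_l$ of the product of $U$ with the variety of injections $\mathbb A^l\to\mathbb A^{l'}$. This is an algebraic space. It is open in a vector bundle of rank $ll'$ over $\mathcal M^b$, with complement of codimension $l'-l+1$.

Take $b$, and then $l'$, large. After a shift and twist by $ll'$, the direct image with compact supports from $Y$ has two properties:

- its trace function approximates the mass of $\mathcal M_a$ to any prescribed power of $q^{-\nu}$;
- over $\mathbb C$, its perverse cohomology agrees with that of $Rf_!\bar{\mathbb Q}_\ell$ above any prescribed degree.

The $i$-th perverse cohomology sheaf has weights $\le i$ [BBD, §5], so the low degrees go into the error term. In the other degrees, Theorem 1.1.1 shows that the supports over $\mathbb C$ meet $\mathcal A^{\rm nod}$. These finitely many sheaves and their geometric constituents specialize well at almost all primes [BBD, §6.1].

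The same holds with the sign $z^{\deg\operatorname{div}\delta(s)}$, which is locally constant on $\mathcal M$. Now apply Proposition 5.1.1. The factor $\#\pi_1(J)_\Gamma$ is periodic in $\nu$, and $c^{-1}$ is a bounded exponential sum in $\nu$. Multiplying by $c^{-1}$ and dividing by the former both preserve admissibility.

*Step 2. We have $\Delta=O(q^{-\nu(A-\dim\mathcal A)})$.*

By Lemma 5.2.1, the admissible part is $O(q^{-\nu A})$ on $\mathcal A^{\rm nod}$. By Chebotarev's theorem, its restriction to that open set is a combination of sheaves of pointwise weights $\le-2A$. It is therefore a combination of perverse sheaves of weights $\le-2A+\dim\mathcal A$. But the simple constituents of an admissible function remain non-zero, simple and distinct on $\mathcal A^{\rm nod}$. So they all have weights $\le-2A+\dim\mathcal A$, and the bound follows.

*Step 3. We have $\Delta=0$.*

Fix $a\in\mathcal A^\sharp(\kappa)$, and multiply $\Delta(a)$ by the product of the $\operatorname{vol}G(O_v)$ over the zeros of $D(a)$. As a function of $\nu$, the result is a finite sum $\sum c_i\alpha_i^\nu$. Moreover $|\alpha_i|\ge q^{-A_0}$, with $A_0$ depending only on $(G,V,n,d)$. For the first term of $\Delta$, this is because the $\Phi_v$ count jets of bounded order and the $L$-functions have bounded conductor. For the second, it is because $j_{!*}\mathcal E$ comes from finitely many mixed complexes over a localization of the integers of $k$.

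Taking $A>A_0+\dim\mathcal A$ in Step 2 shows that the sum vanishes identically. ∎

## 6. The fundamental lemma

### 6.1. From curves to arcs

Take $D$ adapted to both representations, and singular along the cone in Theorem 1.1.3. Impose full monodromy for both. Then $\Phi_1(a)=\Phi_2(a)$ whenever $\operatorname{val}D(a)\le1$. By continuity, it suffices to prove the theorem where $D(a)\neq0$.

**6.1.1. Lemma.** *Let $U$ be $V_1$ or $\mathfrak c$, and let $d>n_1$. In large characteristic, every point of $U(\kappa[t]/t^{n_1})$ extends to a section of $U$ twisted by $\mathcal O(d)$ whose associated curve has full monodromy, is transversal to $\{D=0\}$ away from $t=0$, and misses it at $\infty$.*

*Proof.* The sections with the given jet form an affine space. It surjects onto the first-order jets at any other point, and onto the values at any two other points.

The function $D$ is squarefree on $U$, by Lemma 4.1.1. So the non-transversal first-order jets have codimension two, and a general section is transversal away from $0$.

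The monodromy cover of $\mathfrak c^\circ$ stays connected over $U$, since the generic fibre of $U\to\mathfrak c$ is connected. By surjectivity at pairs of points, the fibre square of the family of covers over the space of sections is irreducible. So the general cover is geometrically irreducible.

The bad sections lie in a hypersurface of bounded degree, which misses a $\kappa$-point when $q$ is large. ∎

I use the following consequences of the work of Cluckers and Loeser [CL1, CL2], as in [CHL]. They hold for local fields $F$ of large residue characteristic.

- Constructible motivic functions are stable under sums, products and integration.
- Whether such a function vanishes identically depends only on the residue field.
- Such a function of an integer $i\ge0$ eventually satisfies a linear recurrence, whose order and starting point are bounded independently of $F$.

*Proof of Theorem 1.1.3.* By §4.1, the functions $\#G_j(\kappa)\Phi_j$ are constructible. Apply the last fact to
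$$i\longmapsto\#G_1(\kappa)^2\,\#G_2(\kappa)^2\int_{\operatorname{val}D(a)=i}(\Phi_1-\Phi_2)^2 .$$
It shows that there is an $n_0$ such that we need only treat arcs $a_0$ with $\operatorname{val}D(a_0)\le n_0$. By the second fact we may take $F=\kappa((t))$. Put $n_1=2en_0+1$ and $n=2n_0$, and fix a large $d$.

On $\mathcal A^\diamond$ the two Euler products agree. By Chebotarev's theorem, $c_2^{-1}\mathcal E_1=c_1^{-1}\mathcal E_2$ as virtual local systems, where each $c_j^{-1}$ is viewed as a geometrically constant one. Applying $j_{!*}$ and Theorem 1.1.2, we obtain
$$\prod_v\Phi_{1,v}(a)=\prod_v\Phi_{2,v}(a)\qquad\text{for all }a\in\mathcal A^\sharp(\kappa).\tag{6.1}$$
The same holds in degree $2d$.

Suppose first that $a_0$ lifts to $V_1(O)$. Extend a lift by Lemma 6.1.1, and let $a$ be the resulting curve. At each $v\ne0$ we have $\Phi_{1,v}(a)=\Phi_{2,v}(a)>0$, since $a$ is transversal there and lifts to $V_1$. The product of these factors is non-zero, so (6.1) gives $\Phi_1(a_0)=\Phi_2(a_0)$.

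Otherwise $\Phi_1(a_0)=0$. Extend $a_0$ to a curve $a$ by Lemma 6.1.1 with $U=\mathfrak c$. Let $P_1,\dots,P_l$ be the monic irreducible factors of $D(a)$ other than $t$. By Weil's bound, there is a non-zero square $\alpha\in\kappa$ such that all $P_i(\alpha)$ are non-squares.

Pull $a$ back along $t=\alpha-u^2$. This cover is split at $0$ and inert at the $P_i$. It is ramified only where $D(a)\ne0$, so it preserves full monodromy. At the inert places $\epsilon=1$, so the local factors there are positive by Lemma 4.2.1. Now (6.1) gives $\Phi_2(a_0)^2=\Phi_1(a_0)^2=0$. ∎

**6.1.2. Example.** Two known results are special cases.

For $\mathfrak{gl}_r\oplus k^r\oplus(k^r)^*$ with $\delta=\det(v,Xv,\dots,X^{r-1}v)$, and for its unitary form, $J$ is trivial. Both counts are $1$ off the discriminant and $1+z$ on it. This gives the Jacquet–Rallis fundamental lemma for Lie algebras [Y1].

For the adjoint representations of the split adjoint groups of types $B_r$ and $C_r$, all strata have $m=2$ and the systems $M_1$ agree. This gives the non-standard fundamental lemma of [N1] for that pair.

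### 6.2. Proof of Theorem 1.1.4

In both parts $J$ is a form of $\mathrm{SL}_2^r$, resp. $\mathrm{Spin}_8$, so (H) holds.

**(1)** The quotient is the space of monic polynomials of degree $r$. The only non-principal stratum of codimension one is the discriminant, with the given $m$.

For $m=4$, the system $M_2$ is the permutation representation of $S_r$. For $m=8$, the systems $M_2$ and $M_6$ are trivial, and $M_4$ is the two-dimensional representation of $S_3$. By Lemma 4.2.1, the asserted formula holds when $\operatorname{val}D(a)\le1$, because $O[y]/(a)$ is then a maximal order.

For $a\in\mathcal A^\sharp$, let $Y_a$ be the spectral curve $a(y)=0$. It is integral, by full monodromy. The family is locally versal at its singular points, because $D$ kills the Tjurina algebras and $d\ge2en$. So its relative Hilbert schemes are smooth [Sh]. By the support theorem of [MS1], proved independently in [MY], the direct images from these Hilbert schemes are sums of intermediate extensions with full support.

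The product $\prod_v\zeta_{a,v}(s)$ is the generating series for the numbers of points of the Hilbert schemes of $Y_a$. It is a rational function of $q^{-s}$ with denominator $(1-q^{-s})(1-q^{1-s})$, and with numerator of degree twice the arithmetic genus. So only finitely many Hilbert schemes are involved. In almost all characteristics, the numerator is therefore a combination of trace functions with full support.

By Theorem 1.1.2, the Euler products of the two sides of the asserted formula agree on $\mathcal A^\sharp$, since they agree on $\mathcal A^\diamond$. All local factors are positive, so Lemma 6.1.1 with $U=\mathfrak c$ isolates the factor at $t=0$.

Finally, $\zeta_a(m/2)$ is constructible. Up to a constant, it is the integral of $|\det g|^{m/2-r}$ over the integral matrices $g$ for which $gO^r$ is stable under the companion matrix of $a$. We conclude as in §6.1.

**(2)** Identify $\mathcal J^*$ with $\mathcal J$ by the trace form. The involution $\sigma(x,y)=(y,x)$ normalizes the action of $G$, and fixes the subgroup $G^1=\mathrm{Sp}_{2r}$, resp. $F_4$, pointwise. The unitary form $V_1$ is the twist of $V_2=\mathcal J\oplus\mathcal J$ by $\sigma$ along $k'/k$.

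Over $\bar\kappa$, every closed orbit contains a point $x=(u,u)$ with $u=\sum u_ie_i$ diagonal, and the invariants are the symmetric functions of the $u_i^2$. So the two quotients coincide. The strata of codimension one are $u_i^2=u_j^2$ and $u_i=0$. We check that $n_{V_1}=n_{V_2}$ in codimension one. We may assume $z=-1$, so that the two Frobenius maps differ by $\sigma$.

Suppose that $u$ is invertible, and chosen so that $u_i^2=u_j^2$ implies $u_i=u_j$. Conjugating $x$ to $(1,u^2)$ shows that its stabilizer $H$ is the stabilizer of $u$ in $G^1$. The slice consists of vectors $(w,w)$. So $\sigma$ fixes $x$, $H$ and the slice pointwise, and $(H,Q)$ has the same $\kappa$-structure on both sides. Since $\delta$ does not vanish on this fibre, the counts agree.

At a general point with $u_r=0$ we have $m=1$, and $N=\{(\alpha e_r,\beta e_r)\}$. The involution fixes the kernel $J$ of the action of $H$ on $N$ pointwise, and exchanges the two isotropic lines. So $\epsilon=-1$ for $V_1$. For $V_2$ the function $\delta$ vanishes on one of the lines, so $\epsilon=z=-1$ by definition. The counts agree again, and Theorem 1.1.3 applies. ∎

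## Appendix A. Very unstable bundles

Keep the notation of §5. Bundles on $\mathbb P^1$ are classified by dominant cocharacters $\lambda$. Let $\mathcal M_a^\lambda$ be the corresponding part of $\mathcal M_a$.

**A.1. Lemma.** *There are $c_1,c_2>0$ such that, in characteristic zero or large characteristic, for all $a\in\mathcal A^\sharp$,*
$$\dim\mathcal M_a^\lambda\le c_1-c_2\|\lambda\|.$$
*Given $A$, for large $b$ and $q$ the total mass of the $\mathcal M_a^\lambda(\kappa)$ with $\|\lambda\|>b$ is $O(q^{-A})$.*

*Proof.* All implied constants depend only on $(G,V,d)$. Let $(E,s)\in\mathcal M_a^\lambda$. Put
$$\mathfrak j=\ker\big(E(\mathfrak g)\to E(V)\otimes L\big),\qquad\mathcal K=\ker d\pi_s .$$
Then $\dim\mathcal M_a^\lambda$ is at most the maximum over $s$ of $h^0(\mathcal K)-h^0(E(\mathfrak g))$.

Over $\{D\circ\pi\ne0\}$ there is an equivariant homogeneous projector $\mathrm{pr}(x)$ of $\mathfrak g$ onto the Lie algebra of the stabilizer. There is also an equivariant inverse to the isomorphism $\ker\mathrm{pr}(x)\to\ker d\pi_x$. Clearing denominators by a power of $D$, we get, for a constant $l$, a map $E(\mathfrak g)\to\mathfrak j(l)$ and an injection $\mathfrak j\oplus\mathcal K(-l)\to E(\mathfrak g)$. Hence
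$$\dim\mathcal M_a^\lambda\le O(1)-\min_sh^0(\mathfrak j).$$

The section $s$ involves only weights with $\langle\cdot,\lambda\rangle\ge-d$. As in Proposition 3.2.1, there is a rational $\lambda'$, within bounded distance of $\lambda$, which is non-negative on these weights. We may assume $\lambda'\neq0$.

Over the function field, let $s_0$ be the limit of $s$ along $\lambda'$. It lies over the same point of $\mathfrak c^\circ$, and $\lambda'$ is a rational cocharacter of $J_{s_0}$. By (H) and full monodromy, $J_{s_0}$ has no non-trivial characters, so $\lambda'$ lands in its derived group. Thus $\lambda'$ has a weight $w\gg\|\lambda'\|$ on the Lie algebra of $J_{s_0}$.

The projector $\mathrm{pr}(s_0)$ is the limit of the conjugates of $\mathrm{pr}(s)$ along $\lambda'$. So $\mathrm{pr}(s)$ is non-zero on $\mathfrak g^{\lambda'=w}$. The corresponding summands of $E(\mathfrak g)$ have degree $\ge w-O(1)$, and one of them maps non-trivially to $\mathfrak j(l)$. Hence $h^0(\mathfrak j)\ge w-O(1)$, which proves the dimension bound.

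The sections $s$ with $\pi(s)=a$ form a subvariety of an affine space of dimension $O(1+\|\lambda\|)$, defined by equations of bounded degree. The group $\operatorname{Aut}E$ is connected, of rank equal to that of $G$. By Bézout's theorem, the mass of $\mathcal M_a^\lambda(\kappa)$ is therefore at most $c_3^{1+\|\lambda\|}q^{c_1-c_2\|\lambda\|}$. Summing over $\lambda$ gives the last assertion. ∎
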